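\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}^{2}_{\mathbb{C}}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\slope}{sl}
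\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Explicit bounds for the Poincaré problem in the dicritical case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a foliation of degree $d$ on $\PP$ without Liouvillian first integral and let $C$ be an irreducible invariant algebraic curve. With no assumption on the singularities of $\F$, we prove that $\deg(C)\leq c\,d\,(d^{2}+b)$, where $b$ is the number of blow-ups needed to make $C$ smooth and $c$ is an absolute constant. A study of the multiplicities of $C$ then eliminates $b$ and gives $\deg(C)\leq d^{cd^{2}}$. Both bounds are established on an arbitrary polarized surface.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\F$ be a holomorphic foliation of degree $d$ on $\PP$ and let $C$ be an irreducible algebraic curve invariant by $\F$. The \emph{Poincaré problem} asks how large $\deg(C)$ can be when $d$ is given. One has $\deg(C)\leq d+2$ if $C$ is nodal, by D.~Cerveau and A.~Lins Neto \cite{CL}, or if $C$ avoids the dicritical singularities, by M.~Carnicer \cite{Car}. In the dicritical case there is no bound valid for all foliations. The degree is unbounded for the linear foliations $px\,\dd y-qy\,\dd x$ and for the pencils of Lins Neto \cite{LN}. It remains so in the absence of rational first integrals, as J.~Moulin Ollagnier \cite{MO} and C.~Christopher and J.~Llibre \cite{ChL} have shown.

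For this reason, the known bounds in the dicritical case require information about the curve. N.~Corral and P.~Fernández \cite{CF} treat curves whose branches are isolated separatrices. Y.~Genzmer and R.~Mol \cite[Theorem E]{GM} allow a prescribed number of branches on certain dicritical components and forbid them on those of valence two. The bounds of J.~V.~Pereira \cite{Per2} and of Pereira and R.~Svaldi \cite{PS} involve the genus. Two other results concern integrable foliations. G.~Cousin, Lins Neto and Pereira \cite{CLP} find an invariant curve of degree at most $12(d-1)$ when there is a Liouvillian first integral but no rational one. Recently, B.~Huang, K.~Liu and L.~Zhang \cite{HLZ} proved that the existence of a rational first integral is decidable. As they point out, this gives no bound for an invariant curve when there is no pencil.

All the counterexamples above have a Liouvillian first integral. We show that, as soon as $\F$ has none, the Poincaré problem has an explicit solution, whatever the singularities of $\F$ and the branches of $C$ may be. Theorem~\ref{thmA} gives
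\[
\deg(C)\leq c\,d\,\bigl(d^{2}+b(C)\bigr),
\]
where $b(C)$ is the number of blow-ups needed to make $C$ smooth and $c$ is an absolute, effectively computable constant. Neither the number of branches nor the genus appears. For instance, the bound is cubic in $d$ when $\F$ is non-degenerate and its dicritical points are radial. Theorem~\ref{thmB} removes all reference to the singularities:
\[
\deg(C)\leq d^{\,cd^{2}}.
\]
Thus a single irreducible algebraic solution of higher degree forces the equation to be integrable by quadratures. Both theorems are proved on any polarized surface, so they also apply to implicit first order equations. We do not know whether the second bound can be made polynomial in $d$.

The reason behind Theorem~\ref{thmA} is the following. Along an invariant curve, a certain affine bundle of connections has a canonical horizontal section, constructed in section~\ref{sec-connection}. This produces a foliation on a fourfold which has a first integral over $C$, but no global one. In section~\ref{sec-polynomial} we take a linear system of small volume on this fourfold. The first integral over $C$ makes its generalized Wronskians vanish to high order, while the zero estimate of section~\ref{sec-zero} keeps their degrees small. To pass to Theorem~\ref{thmB} we must bound $b(C)$. In section~\ref{sec-jets}, Bogomolov's inequality for a bundle of transverse jets shows that many infinitely near points of small multiplicity have to be balanced by points of larger multiplicity. In section~\ref{sec-uniform} we iterate this fact until the total multiplicity available is exhausted.

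Several ingredients come from elsewhere. Wronskians along a foliation are the extactic curves of \cite{Per1}. The use of bases adapted to several vanishing conditions follows P.~Corvaja and U.~Zannier \cite{CZ}. Our zero estimate adapts the proof of the product theorem of G.~Faltings \cite{Fal} and the differentiation of the base point due to L.~Ein, O.~Küchle and R.~Lazarsfeld \cite{EKL}. The canonical section is a geometric form of the expression $f''/f'-2f'/f$, familiar in the study of meromorphic functions sharing a value \cite{YY}.

\section{Basic notions and notations}

Our reference for foliations on surfaces is \cite{Bru}. Let $S$ be a smooth complex projective surface, $H$ a very ample divisor and $\F$ a foliation on $S$ with isolated singularities. Its canonical bundle $K$ and its normal bundle $N$ fit into an exact sequence
\begin{equation}\label{eq-basic}
0\to N^{*}\to\Omega^{1}\to\mathcal{I}\otimes K\to0,
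\end{equation}
where $\mathcal{I}$ is the singular ideal, whose colength at $p$ is the Milnor number $\mu_{p}$. We put $\mu(S)=\sum\mu_{p}$ and $S^{\circ}=S\setminus\Sing(\F)$. Line bundles are written additively in intersection numbers.

\begin{defn}
Let $d\geq2$ be an integer. The pair $(\F,H)$ has \emph{complexity at most} $d$ if
\[
H^{2},\ |K\cdot H|,\ |N\cdot H|\leq d\qquad\text{and}\qquad|N^{2}|,\ \mu(S)\leq d^{2}.
\]
\end{defn}

A foliation of degree $d$ on $\PP$, polarized by a line, has complexity at most $d+2$. The constants implied by $O(\cdot)$ are absolute and effectively computable.

A \emph{partial connection} on a vector bundle $V$ is a map $V\to V\otimes K$ satisfying the Leibniz rule along $\F$. The sections it kills are called \emph{horizontal}. We define partial connections by giving horizontal frames at regular points; they extend to the singular points by Hartogs' theorem, and so are algebraic. The Bott connection on $N^{*}$ is the one whose horizontal sections are the closed forms. The foliation is \emph{transversely affine} if the Bott connection extends to a flat rational connection on $N^{*}$. Equivalently, a rational form $\omega$ defining $\F$ satisfies $\dd\omega=\eta\wedge\omega$ with $\eta$ rational and closed. By Singer's theorem \cite{Sin}, a foliation on $\PP$ is transversely affine if and only if it has a Liouvillian first integral.

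\smallskip
\noindent\textbf{Standing assumptions.} Until the end of the proof of Theorem~\ref{thmB}, the pair $(\F,H)$ has complexity at most $d$, the foliation $\F$ is not transversely affine, and $C$ is an irreducible invariant curve with $n=H\cdot C>d$. For $n\leq d$ there will be nothing to prove.
\smallskip

Let $p_{1},\dots,p_{b}$ be the singular points of $C$, infinitely near ones included, and let $m_{i}\geq2$ be their multiplicities. Thus $b=b(C)$. A \emph{partial desingularization} $X\to S$ is obtained by blowing up a set of $b_{X}$ of these points which contains the predecessors of each of its members. We denote by $Y$ the one with $b_{Y}=b$. On $X$, the letter $H$ stands for the pull-back, $C_{X}$ for the strict transform and $N_{X}$ for the normal bundle of the induced foliation. Subscripts are dropped when the surface is clear. Each $p_{i}$ is singular for the foliation, so $S^{\circ}$ is an open subset of $X$. We have
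\begin{equation}\label{eq-blowup}
\begin{gathered}
N_{X}^{2}=N_{S}^{2}-\sum l_{i}^{2},\qquad N_{X}\cdot C_{X}=N_{S}\cdot C_{S}-\sum l_{i}m_{i},\\
\mu(X)=\mu(S)-\sum(l_{i}^{2}-l_{i}-1),
\end{gathered}
\end{equation}
the sums running over the points blown up. Here $l_{i}\geq1$ is the algebraic multiplicity of the foliation at $p_{i}$, increased by one if the blow-up is dicritical.

\begin{lem}\label{lem-resolution}
Every partial desingularization $X$ satisfies
\[
\mu(X)\leq d^{2}+b_{X},\qquad N_{X}^{2}=-b_{X}+O(d^{2}),\qquad\sum_{p\in C_{X}}\mu_{p}=O(d^{2}).
\]
\end{lem}

\begin{proof}
The first inequality follows from \eqref{eq-blowup}. Call a singularity \emph{elementary} if its linear part is not nilpotent; blowing it up yields only elementary ones. A singularity $p$ is resolved into elementary ones by at most $2\mu_{p}+1$ blow-ups \cite[Theorem 8.15]{IY}. Hence only $O(d^{2})$ centers of $X\to S$ are non-elementary. Blow these up first, obtaining $X_{0}$. By \eqref{eq-blowup}, both $\mu(X_{0})$ and the sum of $l_{i}^{2}-1$ over these centers are $O(d^{2})$. Now let $p$ be a singular point of the foliation on $X_{0}$ over which further blow-ups are made. It is elementary and $C$ is singular there. This leaves two cases, since a Poincaré--Dulac singularity has just one separatrix, which is smooth.

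\smallskip
\noindent\underline{\it First case:} $p$ is reduced. Then $C$ has two smooth transverse branches at $p$. There is one blow-up, it has $l=1$, and the Milnor numbers over $p$ add up to $\mu_{p}+1$.

\smallskip
\noindent\underline{\it Second case:} $p$ is a linear node with positive rational eigenvalue ratio. Blowing up such a point gives $l=2$ and no singularity if it is radial. Otherwise it gives $l=1$, one node and one non-degenerate saddle. The separatrices of the successive saddles are exceptional curves or strict transforms of the two axes at $p$. So no saddle is blown up, at most one center has $l=2$, and $C_{X}$ passes through at most three singular points over $p$, all non-degenerate.

\smallskip
Summing over the singular points of $X_{0}$ proves the lemma.
\end{proof}

On $Y$ we can write locally $C=\{y=0\}$, with $\F$ given by
\begin{equation}\label{eq-local}
\omega=P\,\dd y-yQ\,\dd x.
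\end{equation}
The $GSV$-index of $C$ at the origin $p$ is $\ord_{x}P(x,0)\leq\mu_{p}$. If $Z$ is the sum of these indices, then
\begin{equation}\label{eq-gsv}
N_{Y}\cdot C_{Y}=C_{Y}^{2}+Z,\qquad0\leq Z=O(d^{2}).
\end{equation}
By \eqref{eq-local}, $N^{*}(C)$ is a subsheaf of $\Omega^{1}_{Y}(\log C)$, so it is not big by Bogomolov's lemma \cite{Bog}, \cite[Corollary 6.9]{EV}. Its $H$-degree is positive, hence $(C-N)^{2}\leq0$. In other words,
\begin{equation}\label{eq-lower}
C_{Y}^{2}\geq N_{Y}^{2}-2Z\geq-b-O(d^{2}).
\end{equation}

\section{Transverse jets and the multiplicities of an invariant curve}\label{sec-jets}

Fix a partial desingularization $X$ and an integer $w\geq2$. Since $C$ is invariant, differentiation along $\F$ is a partial connection on $\OO_{X}(C)$. It induces a linear map of jet bundles
\[
\rho:J^{w}(\OO_{X}(C))\to J^{w-1}(\OO_{X}(C)\otimes K),
\]
which is onto at the regular points. Its kernel $\TT^{w}$ is reflexive, hence locally free, of rank $w+1$. Near a regular point with local first integral $t$, it consists of the jets of sections depending only on $t$. It is thus pulled back from the $t$-disc, and this gives it a partial connection. Outside the singular points, the order of vanishing filters $\TT^{w}$ with quotients $C-jN$, for $0\leq j\leq w$.

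The jet $\xi$ of the section $1$ of $\OO_{X}(C)$ is a horizontal section of $\TT^{w}$. Already its $1$-jet is non-zero at each regular point. Let $\pi:X'\to X$ be a further partial desingularization and let $G$ be the divisorial part of the zeros of $\pi^{*}\xi$. It is $\pi$-exceptional, and
\[
\EE=\pi^{*}\TT^{w}/\OO_{X'}(G)
\]
is torsion free of rank $w$. We write $\slope$ for the slope with respect to $H$. It depends only on the restriction to $S^{\circ}$.

\begin{lem}\label{lem-slopes}
The Harder--Narasimhan slopes of $\EE$ differ from $\slope(\EE)$ by at most $2wd$.
\end{lem}

\begin{proof}
At a general point, where $t=t_{0}$, the fiber of $\EE$ is the space of $w$-jets of first integrals modulo constants. This is $\mm/\mm^{w+1}$, with $\mm=(t-t_{0})$. For $2\leq j\leq w$, let $\EE_{j}$ be the saturated subsheaf with general fiber $\mm^{j}/\mm^{w+1}$.

These are the only non-trivial saturated subsheaves invariant by the partial connection. Indeed, for some $j<w$ the general fiber of any other would contain an element of order $j$ and none of order $j+1$. It would therefore single out a line in $\mm^{j}/\mm^{j+2}$, spanned by $\phi^{j}$ for a unique $\phi=(t-t_{0})+a\,(t-t_{0})^{2}$. By invariance, $a$ depends only on $t_{0}$. Requiring $\dd\phi$ to have zero covariant derivative at the point defines intrinsically a rational connection on $N^{*}$. It is given by $\nabla\dd t=-2a(t)\,\dd t\otimes\dd t$, so it is flat and extends the Bott connection, against our assumption.

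Call a step $\EE'$ of the Harder--Narasimhan filtration \emph{wide} if
\[
\slope_{\min}(\EE')-\slope_{\max}(\EE/\EE')>d.
\]
For such a step, the linear map $\EE'\to(\EE/\EE')\otimes K$ induced over $S^{\circ}$ by the partial connection vanishes. Thus $\EE'=\EE_{j}$ for some $j$. Over $S^{\circ}$ we have $\EE_{j}\simeq\ker(\TT^{w}\to\TT^{j-1})$ and $\EE/\EE_{j}\simeq\TT^{j-1}/\OO$, whence
\[
\slope(\EE_{j})-\slope(\EE/\EE_{j})=-\frac{n}{j-1}-\frac{w}{2}\,N\cdot H\leq wd.
\]
Both of these slopes are then within $wd$ of $\slope(\EE)$. Taking the first wide step gives $\slope_{\max}(\EE)\leq\slope(\EE')+wd\leq\slope(\EE)+2wd$. Taking the last one bounds $\slope_{\min}(\EE)$ in the same way. If there is no wide step, the assertion is clear.
\end{proof}

\begin{prop}\label{prop-bogomolov}
We have \ $w\,N_{X}\cdot C_{X}-C_{X}^{2}-G^{2}\leq O\bigl(w^{3}(d^{2}+b_{X})\bigr)$.
\end{prop}

\begin{proof}
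Put $\Delta=c_{1}(\EE)^{2}-2w\ch_{2}(\EE)$. Bogomolov's inequality, in the form of \cite[Theorem 5.1]{Lan}, which allows $H$ to be merely nef, reads
\[
H^{2}\,\Delta+w^{2}\bigl(\slope_{\max}(\EE)-\slope(\EE)\bigr)\bigl(\slope(\EE)-\slope_{\min}(\EE)\bigr)\geq0.
\]
By Lemma~\ref{lem-slopes}, $\Delta\geq-4w^{4}d^{2}$.

For $V$ of rank two and a line bundle $L$, the coefficient of $c_{2}(V)$ in $\ch_{2}(\Sym^{j}V\otimes L)$ is $-\binom{j+2}{3}$. By \eqref{eq-basic}, $c_{2}(\Omega^{1}_{X})=-K\cdot N+\mu(X)$. The cokernel of $\rho$ has finite length, so it contributes non-negatively to $\ch_{2}(\TT^{w})$. Subtracting the Chern characters of the two jet bundles, we get
\[
\ch_{2}(\TT^{w})\geq\frac12\sum_{j=0}^{w}(C-jN)^{2}-\binom{w+2}{3}\mu(X).
\]
Moreover $c_{1}(\EE)=(w+1)\pi^{*}(C-\frac{w}{2}N)-G$ and $\ch_{2}(\EE)=\ch_{2}(\TT^{w})-\frac12G^{2}$. Hence
\[
\frac{\Delta}{w+1}\leq C^{2}-w\,N\cdot C+G^{2}-\frac{w^{2}(w-1)}{12}N^{2}+\frac{w^{2}(w+2)}{3}\mu(X),
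\]
and Lemma~\ref{lem-resolution} finishes the proof.
\end{proof}

Take $X=X'=Y$ and $w=2$. Together with \eqref{eq-gsv} and \eqref{eq-lower}, this yields:

\begin{cor}\label{cor-chern}
Let $e=d^{2}+b$. On $Y$, the numbers $|C^{2}|$, $|N\cdot C|$, $|N^{2}|$, $Z$ and $\mu(Y)$ are all $O(e)$.
\end{cor}

Large values of $w$ give information on the multiplicities of $C$. Set
\[
M(x)=\sum_{m_{i}\leq x}(m_{i}-1),\qquad M=\sum_{i=1}^{b}(m_{i}-1).
\]

\begin{prop}\label{prop-doubling}
There is an absolute constant $A$ such that, for all integers $2\leq x\leq w\leq W$,
\[
M(W)\geq\Bigl(2-\frac{x+1}{w}\Bigr)M(x)-A\Bigl(\frac{w^{2}M}{W}+wWd^{2}\Bigr).
\]
\end{prop}

\begin{proof}
Let $X$ be obtained by blowing up the points with $m_{i}>W$, and $X'$ by blowing up those with $m_{i}>w$. Then $b_{X}\leq M/W$. Let $D_{i}$ be the total transform on $X'$ of the exceptional curve of $p_{i}$, and put
\[
G_{0}=\sum_{w<m_{i}\leq W}(m_{i}-w)D_{i}.
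\]
We first compare $G$ with $G_{0}$. Let $p\in X$ be a center of $\pi$ and let $f$ be an equation of $C_{X}$ at $p$. In $J^{w}(\OO_{X}(C))$, the components of $\xi$ are the derivatives of $f$ of order at most $w$. Take coordinates $z_{1},z_{2}$ centered at $p$. For a function $g$ and an exceptional prime divisor over $p$, the form $\dd z_{1}\wedge\dd g=z_{1}g\,\dd\log z_{1}\wedge\dd\log g$ vanishes along the divisor at least as much as $g$ does. The same holds with $z_{2}$. Dividing by $\dd z_{1}\wedge\dd z_{2}$, we see that a partial derivative lowers the order by at most the coefficient of the divisor in $K_{X'/X}=\sum D_{i}$. Hence all these components vanish on $G_{0}$.

This does not quite give $G\geq G_{0}$, because $\TT^{w}$ need not be a subbundle of the jet bundle at $p$. The graded pieces of $\rho$ are the contractions $\Sym^{j}\Omega^{1}\to\Sym^{j-1}\Omega^{1}$ with a generator $v_{1}\partial_{1}+v_{2}\partial_{2}$ of the foliation, for $1\leq j\leq w$. Up to constants, their maximal minors include $v_{1}^{j}$ and $v_{2}^{j}$. So the cokernel of $\rho$ is killed by $\mm_{p}^{k_{p}}$, where $k_{p}=w(w+1)\mu_{p}$. For $g\in\mm_{p}^{k_{p}}$, choose a local map $\theta$ with $\rho\theta=g$. Then $g-\theta\rho$ sends the jet bundle into $\TT^{w}$ and sends $\xi$ to $g\xi$. Consequently
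\[
G+\sum_{p}k_{p}D_{p}\geq G_{0},
\]
where $\sum k_{p}=O(w^{2}d^{2})$ by Lemma~\ref{lem-resolution}. By the proximity inequalities, $-G_{0}$ has non-negative degree on every $\pi$-exceptional curve. Thus $-G\cdot G_{0}\geq-G_{0}^{2}-W\sum k_{p}$. Since $(G-G_{0})^{2}\leq0$, it follows that
\[
-G^{2}\geq\sum_{w<m_{i}\leq W}(m_{i}-w)^{2}-O(w^{2}Wd^{2}).
\]

On the other hand, \eqref{eq-blowup}, \eqref{eq-gsv} and \eqref{eq-lower} give
\[
w\,N_{X}\cdot C_{X}-C_{X}^{2}\geq\sum_{m_{i}\leq W}m_{i}(w-m_{i})-(w-1)b-O(wd^{2}).
\]
Insert the last two inequalities in Proposition~\ref{prop-bogomolov}, and distribute the term $(w-1)b$ among the $b$ points. A point of multiplicity $m\leq w$ contributes $(m-1)(w-m-1)$. A point with $w<m\leq W$ contributes $-w(m-w)-(w-1)$. In both cases the contribution is at least $-w(m-1)$, and for $m\leq x$ it is at least $(w-x-1)(m-1)$. The remaining $b_{X}$ points go into the error term. We obtain
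\[
(w-x-1)M(x)-w\bigl(M(W)-M(x)\bigr)\leq O\Bigl(\frac{w^{3}M}{W}+w^{2}Wd^{2}\Bigr),
\]
which is the assertion.
\end{proof}

\section{The canonical connection along an invariant curve}\label{sec-connection}

We now work on $Y$, where $C$ is smooth. The Bott connection induces a partial connection on $\Theta=N^{*}(2C)$. Consider the Atiyah extension
\[
0\to\Omega^{1}_{Y}\to\mathcal{P}\xrightarrow{\ \epsilon\ }\OO_{Y}\to0,
\]
whose local sections with $\epsilon=1$ are the holomorphic connections on $\Theta$. Restricting a connection to $\F$ and subtracting the Bott connection defines a linear map $\mathcal{P}\to K$, which extends $\Omega^{1}_{Y}\to K$. Its kernel $E$ is a vector bundle of rank two. By \eqref{eq-basic}, there is an exact sequence
\begin{equation}\label{eq-E}
0\to N^{*}\to E\xrightarrow{\ \epsilon\ }\mathcal{I}'\to0,
\end{equation}
where the ideal $\mathcal{I}'$ contains $\mathcal{I}$. In particular $c_{1}(E)=-N$ and $0\leq c_{2}(E)\leq\mu(Y)$.

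Near a regular point, take a submersive first integral $t$ and a closed form $\alpha$ generating $\Theta$. Let $\nabla^{\alpha}$ be the connection for which $\alpha$ is flat. The frames $(\dd t,\nabla^{\alpha})$ of $E$ differ by matrices of first integrals. Declaring them horizontal gives a partial connection on $E$.

\begin{lem}\label{lem-sigma}
The bundle $E|_{C}$ has a horizontal rational section $\sigma$ with $\epsilon(\sigma)=1$, holomorphic at the regular points of the foliation. It spans a line subbundle $\Lambda\subset E|_{C}$ with $-Z\leq\deg\Lambda\leq0$.
\end{lem}

\begin{proof}
At a regular point of $C$, choose $t$ vanishing on $C$. Put $\alpha=\dd t/t^{2}$ and $\sigma=\nabla^{\alpha}|_{C}$. If $t$ is replaced by $\phi(t)=a_{1}t+a_{2}t^{2}+\cdots$, then $\alpha$ is multiplied by $t^{2}\phi'/\phi^{2}\equiv1/a_{1}\bmod t^{2}$. The logarithmic differential of this factor vanishes at the points of $C$, so $\sigma$ is well defined.

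At a singular point we use \eqref{eq-local} and the generator $\alpha_{0}=\omega/y^{2}$ of $\Theta$. At nearby regular points of $C$ we have $t=t_{1}(x)y+\cdots$, with $Pt_{1}'+Qt_{1}=0$ on $C$. As above, $\alpha/\alpha_{0}\equiv1/(t_{1}P)\bmod y^{2}$. Therefore
\[
\sigma=\Bigl(\nabla^{\alpha_{0}}+\frac{\dd P-Q\,\dd x}{P}\Bigr)\Big|_{C}.
\]
The order of the pole is at most the $GSV$-index. Since $\sigma$ has no zeros, the bounds on $\deg\Lambda$ follow.
\end{proof}

Let $\Pi=\operatorname{Proj}\Sym(E\oplus\OO_{Y})$. This fourfold compactifies the total space of $E^{*}$, on which the sections of $E$ are the fiberwise linear functions. The partial connection lifts $\F$ to a foliation by curves $\widetilde{\F}$ on $\Pi$. It is regular over the regular points of $\F$, with local first integrals $t$, $\dd t$ and $\nabla^{\alpha}$. Over $C$, the function $\sigma$ is a first integral of $\widetilde{\F}$. In contrast:

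\begin{lem}\label{lem-nointegral}
Every rational first integral of $\widetilde{\F}$ is constant.
\end{lem}

\begin{proof}
Choose a non-zero rational section $\zeta$ of $N^{*}$ and a rational section $\tau$ of $E$ with $\epsilon(\tau)=1$. Then $\CC(\Pi)=\CC(Y)(\zeta,\tau)$, and $\widetilde{\F}$ is given by a derivation $v$ preserving $\CC(Y)$, with $v(\zeta)$ and $v(\tau)$ in $\CC(Y)\zeta$. Write a non-constant first integral as a quotient of coprime polynomials in $\zeta,\tau$. As $v$ preserves degrees, there is $\kappa\in\CC(Y)$ such that all their homogeneous components $R$ satisfy $v(R)=\kappa R$.

Suppose that one of them is $R=a_{0}\zeta^{j}\tau^{i}+a_{1}\zeta^{j+1}\tau^{i-1}+\cdots$, with $a_{0}\neq0$ and $i\geq1$. The coefficient of $\tau^{i}$ gives $v(a_{0}\zeta^{j})=\kappa a_{0}\zeta^{j}$, so $v$ kills $R/(a_{0}\zeta^{j})$. The coefficient of $\tau^{i-1}$ then shows that $\tau+a_{1}\zeta/(ia_{0})$ is a horizontal section of $E$. Locally it has the form $\nabla^{\alpha}+\phi(t)\dd t$, so it is a flat rational connection extending the Bott connection.

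If no component involves $\tau$, the quotient of two of them is a non-constant first integral $r\zeta^{j}$, with $r\in\CC(Y)$. Then $\F$ is defined by the closed algebraic form $r^{1/j}\zeta$ if $j\neq0$, and by $\dd r$ if $j=0$. In all cases $\F$ would be transversely affine.
\end{proof}

\section{A zero estimate}\label{sec-zero}

Fix integers $T\geq I\geq1$. At a regular point of a foliation by curves, take centered coordinates $(x,z_{2},\dots,z_{r})$ in which the leaves are the sets where $z$ is constant. Give $x$ the weight $1/T$ and each $z_{i}$ the weight $1/I$. Because $T\geq I$, the resulting \emph{weighted order} of a germ does not depend on the coordinates. A linear system \emph{separates $I$-jets} at $q$ if it maps onto $\OO_{q}/\mm_{q}^{I+1}$.

\begin{prop}\label{prop-zero}
Let $\Pi'$ be an irreducible variety of dimension $r$ and degree $\delta$ in a projective space, and let $V$ be its system of hyperplane sections. Let $v$ be a rational vector field on $\Pi'$ with only constant rational first integrals. Suppose that $V$ separates $I$-jets at a general point and that
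\[
TI^{r-1}>r!\,\delta.
\]
Then, at a general point, every non-zero element of $V$ has weighted order less than $r+1$.
\end{prop}

\begin{proof}
Let $\KK=\CC(\Pi')$ and regard $V$ as a subspace of $\KK$. Elements of $\KK\otimes_{\CC}V$ are functions $F(p,q)$ of two points. Let $U_{j}$ consist of those for which $F(p,\cdot)$ has weighted order at least $j$ at $p$, for general $p$. This is expressed by the vanishing of suitable monomials in a rational frame of vector fields containing $v$, hence by linear conditions over $\KK$. We must show that $U_{r+1}=0$. Suppose not.

Vector fields will act on the variable $p$. Expanding $F$ in powers of $q-p$ in the coordinates above, we see that $v$ lowers the weighted order by at most $1/T$, and any other field lowers it by at most $1/I$.

Let $\OO$ be the local ring of $\Pi'\times\Pi'$ along the diagonal. It is a localization of $\KK\otimes\KK$, regular of dimension $r$. The ideals $\mathfrak{a}_{j}=U_{j}\OO$, for $1\leq j\leq r+1$, are proper, non-zero and decreasing. Hence two consecutive ones, $\mathfrak{a}_{j}$ and $\mathfrak{a}_{j+1}$, have the same height $h$. Choose a prime $\pp\supset\mathfrak{a}_{j}$ of height $h$. It is minimal over $\mathfrak{a}_{j+1}$.

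We claim that $v(\pp)\not\subset\pp$. Otherwise, take a non-zero element $\sum a_{i}\otimes b_{i}$ of $\pp$ with as few terms as possible, normalized by $a_{1}=1$. Applying $v$ gives a shorter one, so all $v(a_{i})$ vanish. The $a_{i}$ are then constant, and our element is a unit, which is absurd.

The ring $\OO_{\pp}$ is a local ring of a smooth variety over $1\otimes\KK$, in characteristic zero. We can therefore choose rational vector fields $v_{1}=v,v_{2},\dots,v_{h}$ and parameters $y_{1},\dots,y_{h}$ of $\OO_{\pp}$ such that the matrix $(v_{i}y_{l})$ is the identity modulo $\pp$. Let
\[
\mathcal{G}=\{\gamma\in\mathbb{N}^{h}:\gamma_{1}/T+(\gamma_{2}+\dots+\gamma_{h})/I\leq1\}.
\]
For $\gamma\in\mathcal{G}$, the operator $v^{\gamma}=v_{1}^{\gamma_{1}}\cdots v_{h}^{\gamma_{h}}$ maps $U_{j+1}$ into $U_{j}$. By the Leibniz rule it maps $\mathfrak{a}_{j+1}$ into $\pp$. Impose the conditions $v^{\gamma}F\in\pp\OO_{\pp}$ one at a time, in order of increasing $|\gamma|$. They define a chain of ideals of $\OO_{\pp}$, and the monomials $y^{\gamma}$ show that it decreases strictly. Thus
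\[
\operatorname{length}(\OO_{\pp}/\mathfrak{a}_{j+1}\OO_{\pp})\geq\#\mathcal{G}\geq TI^{h-1}/h!.
\]

Now view $\OO$ as the local ring of $\Pi'_{\KK}$ at its tautological $\KK$-point. The prime $\pp$ defines a subvariety $\Xi$ of codimension $h$ through this point. It is a component of the intersection of $h$ general hyperplanes from $U_{j+1}$, with multiplicity at least the length above. The refined Bézout theorem \cite[Section 12.3]{Ful} gives
\[
\deg(\Xi)\,TI^{h-1}/h!\leq\delta.
\]
Finally, $\KK\otimes V$ contains elements whose leading form at the point is any given form of degree $I$. Choose $r-h$ of them with general leading forms. They cut out the point on $\Xi$ as an isolated point, of multiplicity at least $I^{r-h}$. Hence $\deg(\Xi)\geq I^{r-h}$, and $TI^{r-1}\leq r!\,\delta$. This is a contradiction.
\end{proof}

\section{A polynomial bound for the Poincaré problem}\label{sec-polynomial}

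\begin{maintheorem}\label{thmA}
There is an absolute, effectively computable constant $c$ with the following property. Let $\F$ be a foliation on a smooth projective surface with very ample divisor $H$. Suppose that $(\F,H)$ has complexity at most $d$ and that $\F$ is not transversely affine. Then every irreducible invariant curve $C$ satisfies
\[
H\cdot C\leq c\,d\,\bigl(d^{2}+b(C)\bigr).
\]
\end{maintheorem}

Recall that $e=d^{2}+b$. Throughout this section, $s$ is a positive integer such that
\begin{equation}\label{eq-large}
n\geq c_{0}\,s\,e,
\end{equation}
where $c_{0}$ is a sufficiently large absolute constant. We will show that $s\leq c_{1}d$ for an absolute constant $c_{1}$. Then \eqref{eq-large} must fail for $s=\lfloor c_{1}d\rfloor+1$, which is the theorem.

\subsection{A linear system of small volume}
On $Y$ and $\Pi$ put
\[
u=300s,\qquad L=H+sC,\qquad\mathcal{L}=L\otimes\OO_{\Pi}(u),
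\]
and consider
\[
V_{k}=H^{0}(\Pi,\mathcal{L}^{k})=\bigoplus_{j=0}^{ku}H^{0}(Y,\Sym^{j}E\otimes L^{k}),\qquad\Omega_{k}=k^{4}u^{2}sn.
\]
The symbol $o(\cdot)$ refers to $k\to\infty$, all other data being fixed. In a rational frame $(\zeta,\tau)$ as in Lemma~\ref{lem-nointegral}, the elements of $V_{k}$ are polynomials of degree at most $ku$. By \eqref{eq-E} and Hartogs' theorem, $V_{k}$ has a filtration indexed by the monomials $\zeta^{i}\tau^{j}$, whose corresponding quotient embeds in $H^{0}(Y,kL-iN)$.

By Corollary~\ref{cor-chern} and \eqref{eq-large}, for $0\leq i,a\leq ku$ we have
\begin{equation}\label{eq-numbers}
\begin{aligned}
(kL-iN-aC)\cdot C&=k\bigl(n+O(se)\bigr)\in[kn/2,\,2kn],\\
(kL-iN)\cdot H&=k\bigl(sn+O(sd)\bigr)\in[ksn/2,\,3ksn/2],\\
(kL-iN)^{2}&=k^{2}\bigl(2sn+O(s^{2}e)\bigr)\geq3k^{2}sn/2.
\end{aligned}
\end{equation}

\begin{lem}\label{lem-dimension}
For large $k$ we have $\Omega_{k}/5\leq\dim V_{k}\leq(2+o(1))\,\Omega_{k}$. Moreover, $V_{k}$ contains an element of degree greater than $ks$ in $\tau$, and $H^{0}(Y,kL-iN)\neq0$ for $0\leq i\leq ku$.
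\end{lem}

\begin{proof}
By \eqref{eq-numbers}, a non-zero section of $kL-iN$ vanishes along $C$ to order less than $2ks$. Filtering by this order gives
\begin{equation}\label{eq-h0}
h^{0}(Y,kL-iN)\leq2ks\,(2kn+1).
\end{equation}
Summing over the monomials, we get the upper bound.

For large $k$, the degrees $(kL-iN)\cdot H$ exceed $K_{Y}\cdot H$. By Serre duality, $H^{2}$ vanishes for these line bundles and for $\Sym^{j}E\otimes L^{k}$ with $j\leq ku$. Riemann--Roch and \eqref{eq-numbers} give $h^{0}(kL-iN)>0$. They also give, uniformly in $j$,
\begin{align*}
h^{0}(\Sym^{j}E\otimes L^{k})&\geq\frac12\sum_{i=0}^{j}(kL-iN)^{2}-\binom{j+2}{3}c_{2}(E)+o(k^{3})\\
&\geq\frac{j+1}{2}\,k^{2}sn+o(k^{3}),
\end{align*}
since the term in $c_{2}(E)$ is $(j+1)\,O(k^{2}s^{2}e)$. Hence $\dim V_{k}\geq(1/4-o(1))\,\Omega_{k}$.

Finally, by \eqref{eq-h0}, the elements of degree at most $ks$ in $\tau$ form a subspace of dimension at most $(4/300+o(1))\,\Omega_{k}$, which is therefore proper.
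\end{proof}

\begin{lem}\label{lem-separation}
For large $k$ divisible by $6$, the system $V_{k}$ separates jets of order $I=ks/6$ at a general point of $\Pi$.
\end{lem}

\begin{proof}
By \eqref{eq-large} and \eqref{eq-numbers}, $L$ is nef and $L^{2}\geq2s^{2}$. We first check that its Seshadri constant at a very general point $z_{0}$ of $Y$ is at least $s$. Let $\Gamma$ be an irreducible curve with multiplicity $\nu\geq1$ at $z_{0}$. It moves in a family covering $Y$, and $\Gamma^{2}\geq\nu(\nu-1)$ by \cite{EL}. If $\Gamma^{2}>0$, then $\Gamma^{2}\geq\nu^{2}/2$, and the Hodge index theorem gives $L\cdot\Gamma\geq s\nu$. If $\Gamma^{2}=0$, then $\nu=1$, and $L\cdot\Gamma\geq s$ is clear unless $C\cdot\Gamma=0$. In that case, a member of the family through a point of $C$ must contain $C$, so $H\cdot\Gamma\geq n\geq s$.

Put $k'=k/3$. By Kawamata--Viehweg vanishing, $K_{Y}+lL$ separates $(ls-3)$-jets at $z_{0}$ \cite[Section 5.1]{Laz}. As $L$ is big, $l_{0}L-K_{Y}$ is effective for some $l_{0}$. So, for large $k$, the system $H^{0}(Y,k'L)\subset V_{k'}$ separates $I$-jets at $z_{0}$.

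By Lemma~\ref{lem-dimension}, $V_{k'}$ contains non-zero elements $g_{i}\zeta^{i}$ for $0\leq i\leq I$. Contraction with $\epsilon$ preserves $V_{k'}$ and acts as $\partial/\partial\tau$. Hence $V_{k'}$ also contains elements of each exact degree $0,\dots,I$ in $\tau$. At a very general point $(z_{0},\zeta_{0},\tau_{0})$, linear combinations of these three kinds of elements realize
\[
\begin{gathered}
(z-z_{0})^{\gamma}\bmod(z-z_{0})^{I+1},\qquad(\zeta-\zeta_{0})^{i}\bmod(z-z_{0}),\\
(\tau-\tau_{0})^{j}\bmod(z-z_{0},\,\zeta-\zeta_{0}),
\end{gathered}
\]
for $|\gamma|,i,j\leq I$. Their products lie in $V_{k}$. Order the monomials lexicographically by $(|\gamma|,i)$. The products with $|\gamma|+i+j\leq I$ then form a triangular basis of the space of $I$-jets. Separation of jets is an open condition, so the lemma follows.
\end{proof}

For $a\in\CC$, let $\Sigma_{a}\subset\Pi$ be the closure of the level set $\{\sigma=a\}$. It is an invariant surface lying over $C$.

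\begin{lem}\label{lem-vanishing}
For large $k$ and every $a\in\CC$, the elements of $V_{k}$ vanishing to order at least $5ks$ along $\Sigma_{a}$ form a subspace of dimension at least $\frac12\dim V_{k}$.
\end{lem}

\begin{proof}
Let $\Lambda_{a}\subset(E\oplus\OO)|_{C}$ be the line subbundle spanned by $(\sigma,-a)$, and let $Q_{a}$ be the quotient. We have $\deg\Lambda_{a}=\deg\Lambda$, and $Q_{a}$ is an extension of $E|_{C}/\Lambda$ by a line bundle of degree zero. All these degrees are $O(e)$, by Lemma~\ref{lem-sigma} and Corollary~\ref{cor-chern}.

The surface $\Sigma_{a}=\operatorname{Proj}\Sym Q_{a}$ is smooth. Its conormal bundle is an extension of $\Lambda_{a}\otimes\OO_{\Pi}(-1)$ by $\OO(-C)$. The number of conditions is thus at most
\[
\sum_{i+j<5ks}h^{0}\bigl(C,\ \Sym^{ku-j}Q_{a}\otimes\Lambda_{a}^{j}\otimes L^{k}(-iC)\bigr).
\]
Each of these bundles is filtered by at most $ku+1$ line bundles of degree $k(n+O(se))\leq2kn$. So the sum is at most
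\[
\binom{5ks+1}{2}(ku+1)(2kn+1)=\Bigl(\frac{1}{12}+o(1)\Bigr)\Omega_{k},
\]
and we conclude by Lemma~\ref{lem-dimension}.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}
By Lemma~\ref{lem-dimension}, $\mathcal{L}$ is big, of volume at most $48u^{2}sn$. Fix a large $k$ divisible by $6$. Then $V_{k}$ maps $\Pi$ birationally onto a variety of degree $\delta\leq48\,\Omega_{k}$. With $I=ks/6$, the conditions $T\geq I$ and $TI^{3}>4!\,\delta$ hold for
\[
T=c_{2}\,k\,n,
\]
where $c_{2}$ is an absolute constant. It is essential that $T$ does not involve $s$.

Let $\Pi^{\circ}$ be the part of $\Pi$ over $S^{\circ}$. Let $\mathcal{J}$ be the vector bundle on $\Pi^{\circ}$ whose fiber at $q$ is the space of germs of sections of $\mathcal{L}^{k}$ at $q$, modulo those of weighted order at least $5$. By Lemmas~\ref{lem-nointegral} and~\ref{lem-separation} and Proposition~\ref{prop-zero}, the evaluation map
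\[
\mathrm{ev}:V_{k}\otimes\OO\to\mathcal{J}
\]
is injective at a general point. Filter $\mathcal{J}$ by the order of vanishing along the leaf, and then by the order on the leaf. The quotients are
\begin{equation}\label{eq-graded}
\mathcal{L}^{k}\otimes K^{i}\otimes\Sym^{j}\mathcal{N}^{*},\qquad0\leq i<5T,\quad0\leq j<5I,
\end{equation}
where the conormal bundle $\mathcal{N}^{*}$ of $\widetilde{\F}$ is an extension of $\Omega^{1}_{\Pi/Y}$ by $N^{*}$.

We test $\mathrm{ev}$ on a curve. A general $\Gamma_{0}\in|H|$ lies in $S^{\circ}$, meets $C$ in $n$ distinct points, and has genus $g$ with $2g-2=(H+K-N)\cdot H\leq3d$. Let $B$ be a line bundle of degree $2g+d$ on $\Gamma_{0}$. By \eqref{eq-E}, the bundle $(E\oplus\OO)^{*}\otimes B$ is globally generated. A general section of it lifts $\Gamma_{0}$ to a curve $\Gamma\subset\Pi^{\circ}$ with $\OO_{\Pi}(1)|_{\Gamma}=B$. This curve contains a point where $\mathrm{ev}$ is injective, and it avoids the divisor at infinity over $C$.

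Since $\Omega^{1}_{\Pi/Y}|_{\Gamma}\subset(E\oplus\OO)\otimes B^{-1}$, the maximal slope of $\mathcal{N}^{*}|_{\Gamma}$ is at most $d$. Also $\mathcal{L}\cdot\Gamma=sn+O(sd)$ and $s\leq n$. By \eqref{eq-graded},
\begin{equation}\label{eq-upper}
\slope_{\max}(\mathcal{J}|_{\Gamma})\leq k\,\mathcal{L}\cdot\Gamma+5Td+5Id=ksn+O(knd).
\end{equation}

Let $q$ be one of the $n$ points of $\Gamma$ over $C$, and let $a=\sigma(q)$. Near $q$ we have coordinates $(x,t,\zeta,\tau)$, where $\zeta=\dd t$ and $\tau=\nabla^{\alpha}$ with $\alpha=\dd t/t^{2}$. In them $\widetilde{\F}$ is given by $\partial/\partial x$ and $\Sigma_{a}=\{t=0,\ \tau=a\}$. The components of $\mathrm{ev}(F)$ are partial derivatives of $F$ involving fewer than $5I$ differentiations in $t,\zeta,\tau$. Differentiation in $x$ does not lower the order along $\Sigma_{a}$. So, for $F$ in the subspace of Lemma~\ref{lem-vanishing}, the section $\mathrm{ev}(F)|_{\Gamma}$ vanishes at $q$ to order at least $5ks-5I\geq4ks$.

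Let $\mathcal{W}\subset\mathcal{J}|_{\Gamma}$ be the saturation of the image of $\mathrm{ev}$. Using a basis of $V_{k}$ adapted to that subspace, we see that the determinant of $V_{k}\otimes\OO_{\Gamma}\to\mathcal{W}$ vanishes at $q$ to order at least $2ks\dim V_{k}$. This happens at each of the $n$ points, so $\mathcal{W}$ has slope at least $2ksn$. Comparison with \eqref{eq-upper} gives $s=O(d)$, as required. \qed

\begin{cor}\label{cor-cubic}
Let $\F$ be a foliation of degree $d$ on $\PP$ without Liouvillian first integral. Suppose that its singularities are elementary, and that the dicritical ones have the form $px\,\dd y-qy\,\dd x$ with integers $1\leq p,q\leq h$, for some $h\geq1$. Then every irreducible invariant curve has degree $O(hd^{3})$.
\end{cor}

\begin{proof}
At most $h$ blow-ups are needed over each of the at most $d^{2}+d+1$ singular points.
\end{proof}

\section{A bound independent of the singularities}\label{sec-uniform}

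\begin{maintheorem}\label{thmB}
There is an absolute, effectively computable constant $c$ such that, under the hypotheses of Theorem~\ref{thmA}, every irreducible invariant curve $C$ satisfies
\[
H\cdot C\leq d^{\,cd^{2}}.
\]
\end{maintheorem}

\begin{proof}
We first bound the total $M=\sum(m_{i}-1)$. By \eqref{eq-blowup}, \eqref{eq-gsv} and \eqref{eq-lower},
\[
M\leq N_{S}\cdot C_{S}+O(d^{2}),\qquad C_{S}^{2}=C_{Y}^{2}+\sum m_{i}^{2}\geq-O(d^{2}).
\]
The intersection form is negative definite on the orthogonal complement of $H$. The Cauchy--Schwarz inequality there gives
\[
N_{S}\cdot C_{S}\leq dn+\sqrt{2d^{2}\,\bigl(n^{2}+O(d^{2})\bigr)}.
\]
Hence $M=O(dn)$.

By Theorem~\ref{thmA}, it is enough to prove that $b\leq d^{O(d^{2})}$, and we may suppose $b\geq d^{2}$. The same theorem then gives $n=O(db)$, and so $M=O(d^{2}b)$. With $A$ as in Proposition~\ref{prop-doubling}, choose an integer $D=O(d^{2})$ such that
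\[
D\geq\max(A,d^{2},100),\qquad M\leq Db/2.
\]
Define $x_{0}=D$ and $x_{j+1}=D^{5}x_{j}^{2}$. At most $M/D\leq b/2$ points have multiplicity greater than $D$. Therefore
\begin{equation}\label{eq-start}
M(x_{0})\geq b/2\geq M/D.
\end{equation}
Let $l$ be the integer with $2D<2^{l}\leq4D$, and suppose that $b\geq2Dx_{l}^{2}$. For $j<l$, apply Proposition~\ref{prop-doubling} with $x=x_{j}$, $w=Dx_{j}$ and $W=x_{j+1}=D^{3}w^{2}$. By \eqref{eq-start}, its two error terms satisfy
\[
\frac{Aw^{2}M}{W}\leq\frac{M}{D^{2}}\leq\frac{M(x_{0})}{D},\qquad AwWd^{2}\leq W^{2}\leq\frac{b}{2D}\leq\frac{M(x_{0})}{D}.
\]
Since $(x+1)/w\leq2/D$, we get $M(x_{j+1})\geq(2-4/D)\,M(x_{j})$. Consequently
\[
M\geq M(x_{l})\geq2^{l}\Bigl(1-\frac{2l}{D}\Bigr)M(x_{0})>D\,M(x_{0})\geq M,
\]
which is absurd. Thus $b<2Dx_{l}^{2}$. Finally, $D^{5}x_{l}=D^{6\cdot2^{l}}\leq D^{24D}$, so $b\leq D^{48D}=d^{O(d^{2})}$.
\end{proof}

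\begin{cor}
There is an absolute constant $c$ such that, for a planar polynomial vector field of degree $d\geq2$ without Liouvillian first integral:
\begin{enumerate}[(a)]
\item the union of all invariant algebraic curves has degree at most $d^{cd^{2}}$;
\item if the field is real, it has at most $d^{cd^{2}}$ algebraic limit cycles.
\end{enumerate}
\end{cor}

\begin{proof}
The induced foliation on $\PP$ has degree at most $d$. By the Darboux--Jouanolou theorem \cite{Jou}, it has $O(d^{2})$ irreducible invariant curves, so (a) follows from Theorem~\ref{thmB}. Each algebraic limit cycle is an oval of one of these curves, so (b) follows from Harnack's inequality.
\end{proof}

\subsection{The role of the hypothesis}
Neither theorem extends to all transversely affine foliations. In the pencil of Lins Neto \cite{LN}, the foliations have degree $4$ and the general algebraic leaf is singular only at the twelve radial points. Thus $b(C)\leq12$, while $\deg(C)$ is unbounded. The examples of \cite{MO,ChL} show that, in Theorem~\ref{thmB}, it is not enough to exclude rational first integrals.

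Genzmer and Mol \cite{GM} isolate two local phenomena that can make the degree unbounded: very degenerate branches, and a large number of branches on one dicritical component. By Theorem~\ref{thmB}, in a fixed degree either of them can be unbounded only along foliations with a Liouvillian first integral.

\end{document}
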